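# Exact orthogonal and unitary designs in polynomial time with optimal seed length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact, equal-weight $k$-designs for $\mathrm O(2^n)$ and $\mathrm U(2^n)$, for $k$ up to $2^{\Omega(n)}$. A deterministic algorithm maps a seed of $O(nk)$ bits to an ancilla-free circuit in worst-case time $\mathrm{poly}(n,k)$. The seed length is optimal up to a constant factor. Previous efficiently samplable designs of general order were approximate, and previous exact ones took exponential time to sample.

## 1. Introduction

Let $N=2^n$ and let $G$ be $\mathrm O(N)$ or $\mathrm U(N)$. Let $\mathcal P_t$ be the space of functions on $G$ given by polynomials of total degree at most $t$ in the matrix entries and their conjugates. A random $U\in G$ is *exact to degree $t$* if $\mathbb E f(U)$ equals the Haar integral of $f$ for all $f\in\mathcal P_t$. Exactness to degree $2k$ implies that $\mathbb E[U^{\otimes k}\otimes\bar U^{\otimes k}]$ equals its Haar value, that is, $U$ is an exact $k$-design.

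### Previous results

O'Donnell, Servedio and Paredes [OSP] constructed strongly explicit $\varepsilon$-approximate $k$-designs for both groups. Their seed length is $O(nk+\log(1/\varepsilon))$, and their circuits have $\mathrm{poly}(n,k)\log(1/\varepsilon)$ gates. Baer and Haah [BH] proved constant spectral gaps for random circuits. Building on this, Anshu, Balasubramanian, Haferkamp, Harrow and Tan [ABHHT] obtained unitary designs whose seed length and depth are both $O(nk+\log(1/\varepsilon))$; see also [LH]. All these bounds diverge as $\varepsilon\to0$.

For $\varepsilon=0$, the Clifford group handles $k\le3$ [Web, Zhu]. The exact unitary designs of [BNOZ, Nak] exist for every $k$, but the known circuits have $\exp(O(n\sqrt k))$ gates. The best result to date is due to Du, Cheng and Ma [DCM], who reweight approximate unitary designs to get exact ones supported on low-depth circuits. Sampling from their distribution takes exponential time. They ask whether high-order exact designs can be both quantumly and classically efficient.

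### New results

Our circuits use CNOT gates and one-qubit gates $e^{\mathrm i\theta P}$, where $P$ is a Pauli matrix or the identity. Every angle is specified exactly, as an argument of an algebraic number divided by a power of two. In Theorem 1, each angle can be computed to $b$ bits in time $\mathrm{poly}(n,k,b)$.

**Theorem 1.** *There are an absolute constant $c>0$ and a deterministic algorithm with the following property. Given $G$, $n$ and $k$ with $4k\le 2^{cn}$, and a seed of $O(nk)$ bits, it outputs in worst-case time $\mathrm{poly}(n,k)$ an $n$-qubit circuit without ancillas for an element $U\in G$. For a uniformly random seed, $U$ is exact to degree $2k$.*

For larger $k$ we obtain only an average-case time bound.

**Theorem 2.** *For all sufficiently large $n$ and every $k$, there is such an algorithm with seed length $O(k(n+\log k))$. Every output circuit has $\mathrm{poly}(n,k)$ gates, and the running time is $\mathrm{poly}(n,k)$ on average over the seed.*

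Three remarks put Theorem 1 in context.

1. *The seed length is optimal.* No nonzero homogeneous polynomial $f$ of degree $k$ in the first column can vanish on the design, since $\int|f|^2>0$. So the design has at least $\binom{N+k-1}{k}\ge(N/k)^k$ points, and $(1-c)nk$ bits are necessary.
2. *A fixed finite algebraic gate set cannot work.* With uniform random bits and such gates, only finitely many primes could divide the denominators of rational moments. But $\int|U_{11}|^4$ is $2/(N(N+1))$ for $\mathrm U(N)$ and $3/(N(N+2))$ for $\mathrm O(N)$, and the numbers $2^n+1$ have infinitely many prime divisors.
3. *Approximate designs also improve.* In the unitary case, round our gates by the Solovay–Kitaev theorem. This gives $\varepsilon$-approximate Clifford+$T$ designs with $\mathrm{poly}(n,k,\log(1/\varepsilon))$ gates and seed length $O(nk)$, independent of $\varepsilon$.

We do not attempt to match the circuit depth of [DCM].

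### Idea of the proof

A very accurate design can be made exact by a small reweighting [AL, DCM]. We do not compute the weights. Instead we find an unbiased estimator of the error that is always tiny, and cancel the error one sample at a time.

The obvious correction to a sample $u$ depends on the entries of $u^{-1}$. Estimating these by summing over paths loses more per layer than the layer gains in accuracy. We therefore build an ensemble in which most layers fix a small subspace. On representations of degree close to $t$, each round shrinks the error estimator by about $N^{-9t/16}$. Meanwhile one exactly known matrix element, the *signal*, survives with amplitude about $N^{-t/2}$. After a constant number of rounds the signal is large enough to cancel the error. The cancellation is carried out by moving a single rotation angle.

Alternating Hadamard and diagonal layers go back to [NHKW]. Circuits that fix a vector are combined with random phases, for another purpose, in [DHP].

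## 2. Conventions and a reduction

Until Section 7, fix $t\ge1$ with $2t\le N^c$, where $c$ is sufficiently small. "Efficient" means deterministic time $\mathrm{poly}(n,t)$. The symbol $\tau$ denotes a bound of the form $(2t)^{O(t)}$, which may change from line to line.

Let $r$ be the least power of two with $r\ge8t$. All coefficients are computed exactly in $\mathbb K=\mathbb Q(e^{2\pi\mathrm i/r})$, which contains $\mathrm i$ and $\sqrt2$.

Index the basis of $\mathbb C^N$ by $\mathbb F_2^n$. The first $\log_2r$ bits of $x$ form the first register $x^{(1)}$, and the next $\log_2 r$ bits form the second register $x^{(2)}$. The last bit lies in neither. Let $R$ and $R'$ be the subspaces of strings supported on the first and second register, and let $\Omega=\mathbb F_2^n\setminus R$.

### Guessing and tameness

To *guess* an $m$-bit summation index means to draw it uniformly and multiply the corresponding term by $2^m$. Invalid indices contribute zero. The expectation is the original sum.

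A family of numbers or polynomials is *tame* if each member is the expectation of a random term, a coefficient times a monomial, such that:

- the term is efficiently computable from the member's index and $O(nt)$ uniform bits;
- its degree is $O(t)$, and its coefficient always has modulus $N^{O(t)}$.

Tameness is preserved by sums over $O(nt)$-bit indices and by products of a bounded number of factors.

### Representations

A *tensor representation with $j$ legs* is $\rho(g)=g^{\otimes j_+}\otimes\bar g^{\otimes j_-}$, where $j=j_++j_-$. For $\mathrm O(N)$ we take $j_-=0$. Its basis vectors are $|x\rangle$ with $x\in(\mathbb F_2^n)^j$. Write $\nu(x)$ for the number of legs $i$ with $x_i\in\Omega$.

A pair of legs is *contractible* if $G=\mathrm O(N)$, or if exactly one of the two legs is conjugated. Let $W$ be the span of all tensors that have a factor $\sum_{y\in\mathbb F_2^n}|y,y\rangle$ on some contractible pair. This subspace is $G$-invariant.

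We use the following standard facts, valid for $2t<N$ [GW, Koi]. The space $\mathcal P_t$ is spanned by the matrix coefficients of irreducible representations $(\rho_\lambda,V_\lambda)$ with $|\lambda|\le t$. For $\mathrm O(N)$, the label $\lambda$ is a partition. For $\mathrm U(N)$, it is a pair of partitions of sizes $j_+$ and $j_-$, and $|\lambda|=j_++j_-$. These representations remain irreducible and inequivalent on the identity component $G^0$. The trivial one has $|\lambda|=0$.

Each $V_\lambda$ lies in a tensor representation with $|\lambda|$ legs and is orthogonal to $W$. It is generated by an extreme weight vector $v_\lambda$, whose weight has multiplicity one. Explicitly, $v_\lambda$ is the tensor product of the tensors $f_1\wedge\dots\wedge f_h$ over the columns of $\lambda$, where $h$ is the column length. If $e_1,\dots,e_r$ are the basis vectors indexed by $R$, then:

- for $\mathrm O(N)$, $f_a=e_{2a-1}+\mathrm ie_{2a}$;
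- for $\mathrm U(N)$, $f_a=e_a$ on unconjugated legs and $f_a=e_{t+a}$ on conjugated legs.

Thus $v_\lambda$ is an explicit sum of at most $\tau$ terms, all with every leg in $R$, and $\|v_\lambda\|^2$ is an explicit positive integer. The dimension $d_\lambda\le N^t$ is efficiently computable from Weyl's formula, in which all but $\mathrm{poly}(t)$ factors cancel.

Let $z$ be uniform among the elements with $z^r=I$ in the standard maximal torus of $\mathrm{SO}(\mathbb R^R)$ or $\mathrm U(\mathbb C^R)$. It acts as the identity on $\mathbb C^\Omega$. Write $\rho_\lambda(z)v_\lambda=\eta_\lambda(z)v_\lambda$. Then

$$\mathbb E\big[\overline{\eta_\lambda(z)}\rho_\lambda(z)\big]\ \text{ is the orthogonal projection onto }\mathbb Cv_\lambda.\tag{1}$$

Indeed, all weights of $V_\lambda$ have $\ell_1$-norm at most $|\lambda|$, and the weight of $v_\lambda$ attains this norm on the coordinates of this torus. Since $r>2t$, no other weight is congruent to it modulo $r$ on those coordinates.

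### Reduction to one window

Say that $\lambda$ is *in the window* if $3t/4<|\lambda|\le t$.

**Proposition 3.** *From $O(nt)$ uniform bits one can efficiently compute a circuit for a random $U_t\in G$ such that $\mathbb E\rho_\lambda(U_t)=0$ for every $\lambda$ in the window.*

*Proof of Theorem 1.* Put $t_0=2k$ and $t_{i+1}=\lfloor3t_i/4\rfloor$, stopping at zero. Let $U$ be the product of independent samples $U_{t_i}$. Every $\lambda$ with $1\le|\lambda|\le2k$ lies in some window, so $\mathbb E\rho_\lambda(U)=\prod_i\mathbb E\rho_\lambda(U_{t_i})=0$. The seed length is $O(nk)$ because $\sum_i t_i\le8k$. ∎

Sections 3–6 prove Proposition 3.

## 3. An ensemble whose signal exceeds its error

### The construction

Identify $\mathbb F_2^n$ with $\mathbb F_{2^n}$, and set

$$f(x)=a_0+\sum_{i=1}^{\lfloor t/2\rfloor}\ell_i(x^{2i-1}),\tag{2}$$

where $a_0$ is a uniform bit and the $\ell_i$ are uniform $\mathbb F_2$-linear functionals. The values of $f$ are $t$-wise independent uniform bits [ABI]. It is important that the all-zero seed has probability as large as $\frac12N^{-\lfloor t/2\rfloor}$.

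Let $S=\mathrm{diag}((-1)^{f(x)})$, and let $S^\circ$ be $S$ with its entries on $R$ replaced by $1$.

Let $Z$ be diagonal and equal to $1$ on $R$, with $t$-wise independent entries on $\Omega$. These entries are uniform in $\{\pm1\}$ for $\mathrm O(N)$ and in $\{\pm1,\pm\mathrm i\}$ for $\mathrm U(N)$. Section 6 builds $Z$ from at most two copies of (2).

Next we define a flat orthogonal matrix that preserves $\mathbb C^R$. Let $M=N/r$, and let $H_m$ denote the normalized Walsh–Hadamard matrix of order $m$. Let $\Sigma$ be the reflection of $\mathbb R^M$ that exchanges $|0\rangle$ and $H_M|0\rangle$. Put $F=H_r\otimes(\Sigma H_M)$. Then $F$ preserves both $\mathbb C^R$ and $\mathbb C^\Omega$. Writing $y=(y^{(1)},y')$, the reflection formula gives

$$F_{y\xi}=N^{-1/2}(-1)^{y^{(1)}\cdot\xi^{(1)}}\Big((-1)^{y'\cdot\xi'}+\frac1{\sqrt M-1}\Big)\qquad(y,\xi\in\Omega).\tag{3}$$

Let $B$ apply $H_r$ to the first register and then swap the two registers. Let $\iota=1$ for $\mathrm O(N)$ and $\iota=\mathrm i$ for $\mathrm U(N)$. Let $\Delta$ be diagonal with entries $(-1)^{\xi^{(1)}\cdot\xi^{(2)}}\iota^{\xi_n}$, where $\xi_n$ is the last bit.

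Define the *protected step* and the *exposed step* by

$$P=Z\,FS^\circ F^{\mathsf T},\qquad E=Z\,H_NS\Delta H_N\,B.$$

A *round* is $zP_4P_3P_2P_1E$, with $z$ as in (1) and fresh randomness in every factor. It uses $O(nt)$ bits.

The step $P$ fixes $\mathbb C^R$ pointwise. For $y\in R$ and $x\in R'$, the $(y,x)$ entry of $H_N\Delta H_N$ is $\frac{1+\iota}{2r}(-1)^{y^{(1)}\cdot x^{(2)}}$. Consequently, when the matrix $S$ in the exposed step is the identity,

$$\text{the }R\times R\text{ corner of }P_4P_3P_2P_1E\text{ is }\kappa I,\qquad\kappa=\frac{1+\iota}{2\sqrt r}.\tag{4}$$

### Estimating the error

Fix a tensor representation $\rho$ with $j\le t$ legs. A *path estimator* for a random $g\in G$ is an efficient map from a tuple $x$ and $O(nt)$ uniform bits to a pair $(a,y)$, with $a\in\mathbb K$, such that

$$\mathbb E\big[a|y\rangle\big]\equiv\mathbb E\rho(g)\,|x\rangle\pmod W.$$

Since $W$ is invariant, path estimators for independent factors compose: feed each output tuple to the next estimator and multiply the coefficients.

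The operator $\mathbb E\rho(Z)$ is a diagonal projection. Call the tuples that it keeps *balanced*. The legs of a tuple that carry a given value in $\Omega$ form a *class*. In a balanced tuple every class has even size, and every class of size two is contractible. Legs in $R$ are unconstrained.

**Lemma 4.** *Let $J$ be a set of legs, and let $\mathcal M$ be a set of disjoint pairs in $J$, called ties. Give each tie $b$ a shift $\sigma_b\in\mathbb F_2^n$, which is nonzero if $b$ is contractible. Let $\phi:(\mathbb F_2^n)^J\to\mathbb K$ be efficiently computable. Suppose that $\phi(y)=0$ unless $y_i+y_{i'}=\sigma_b$ for every tie $b=\{i,i'\}$, and that*

$$|\phi|\le\tau N^{-3|J|/4+|\mathcal M|/2}.$$

*Then from $O(nt)$ bits one can efficiently draw $(a,y)$ with $\mathbb E[a|y\rangle]=\sum_{y\text{ balanced}}\phi(y)|y\rangle$. Moreover, $a=0$ whenever $\phi(y)=0$, and*

$$|a|\le\tau N^{-3|J|/4+\nu(y)/2+m(y)/2},$$

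*where $m(y)$ is the number of ties with both entries in $R$.*

*Proof.* Guess the *pattern* of $y$: which legs lie in $R$, their values, and the partition of the other legs into classes. There are at most $\tau$ patterns.

Join two legs if they are tied or lie in the same class. Call a component of this graph *free* if it has no leg in $R$, and let $q$ be the number of free components. Guess the value of the first leg of each free component. The ties and classes now determine all of $y$. Output zero unless $y$ is balanced and has the guessed pattern. Otherwise output $\phi(y)$ times the guessing factor, which is at most $\tau N^q$. Every balanced $y$ in the support of $\phi$ is counted exactly once.

It remains to show that $2q+|\mathcal M|\le\nu(y)+m(y)$ whenever $a\ne0$. We check this on each component.

- In a component that is not free, every tie either contains a leg in $\Omega$ or is counted by $m(y)$.
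- A free component has an even number $s$ of legs and at most $s/2$ ties. If $s\ge4$, then $2+s/2\le s$.
- A free component with two legs is a contractible pair with equal values. It is therefore not a tie, and the inequality reads $2\le2$. ∎

**Lemma 5.** *The steps $E$ and $P$ have path estimators that satisfy, whenever $a\neq0$,*

$$E:\quad|a|\le\tau N^{-3j/4+\nu(x)/2+\nu(y)/2},$$

$$P:\quad|a|\le\tau N^{-\nu(x)/2+\nu(y)/4}\quad\text{and}\quad\nu(y)\le\nu(x).$$

*Proof.* For $t$-wise independent signs $s(\xi)$ and at most $t$ legs, the moment–cumulant formula gives

$$\mathbb E\prod_i s(\xi_i)=\sum_\pi\prod_{b\in\pi}\gamma_{|b|}\,\mathbf 1[\xi_i\text{ is constant on }b].\tag{5}$$

Here $\pi$ ranges over partitions of the legs into even blocks. The cumulants $\gamma_m$ of a random sign are efficiently computable, with $\gamma_2=1$ and $|\gamma_m|\le m^{2m}$. For each $\pi$, the output vector is a tensor product over the blocks. The factor for a block is a sum over one common frequency $\xi$.

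*The exposed step.* Guess one of the $r^j$ terms $|x^*\rangle$ of $\rho(B)|x\rangle$. If $x_i\in R$, then $x_i^*\in R'$. Next guess $\pi$ in (5).

For each block with $|b|\ge4$, guess its frequency. The resulting factor has entries of modulus $N^{1-|b|}\le N^{-3|b|/4}$.

For each pair $b=\{i,i'\}$, sum over the frequency exactly. The factor is

$$N^{-1}\mathbf 1[y_i+y_{i'}=\sigma_b],\qquad\sigma_b=x_i^*+x_{i'}^*+\zeta_b,$$

where $\zeta_b=0$ if $b$ is contractible and $\zeta_b=0\cdots01$ otherwise.

If a contractible pair has $\sigma_b=0$, then the whole term lies in $W$, and we output zero. Otherwise apply Lemma 4, with all the pairs as ties, to account for $\mathbb E\rho(Z)$.

Suppose a tie has $x_i,x_{i'}\in R$. Then its shift is either a nonzero element of $R'$ or has last bit $1$. In both cases the shift is outside the subspace $R$, so $y_i$ and $y_{i'}$ cannot both be in $R$. Hence $m(y)\le\nu(x)$, which gives the first bound.

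*The protected step.* Legs in $R$ are unchanged. Guess $\pi$ on the other legs. For each block with $|b|\ge4$, guess its frequency in $\Omega$. By (3), the resulting factor has entries of modulus at most $4^{|b|}N^{-3|b|/4}$.

For a pair $\{i,i'\}$, the factor is supported on $\Omega^2$. There (3) gives

$$\sum_{\xi\in\Omega}F_{y_i\xi}F_{y_{i'}\xi}F_{x_i\xi}F_{x_{i'}\xi}=N^{-1}\mathbf 1[y_i+y_{i'}=x_i+x_{i'}]+O(\sqrt r\,N^{-3/2}).$$

The left side is efficiently computable, since it expands into sixteen character sums. So the remainder is efficiently computable too. For each pair, guess whether to take the main term or the remainder.

If the pair is contractible and $x_i=x_{i'}$, its main term is $N^{-1}\sum_{y\in\Omega}|y,y\rangle$. Modulo $W$ we may replace this by $-N^{-1}\sum_{y\in R}|y,y\rangle$. Do so, and guess $y\in R$. This moves two legs into $R$ and contributes a factor $-r/N$.

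Let $J$ be the set of legs that remain in $\Omega$. Apply Lemma 4 to $J$, with the other main terms as ties. Here $\nu(y)=|J|$ and $m(y)=0$. Therefore

$$|a|\le\tau N^{-\nu(y)/4}N^{-(\nu(x)-\nu(y))/2},$$

which is the second bound. ∎

**Proposition 6.** *Let $L$ be a constant, and let $u$ be a product of $L$ independent rounds. Let $\lambda$ be in the window, and let $\rho$ be the tensor representation containing $V_\lambda$. The following hold with $\tau$ independent of $L$.*

*(a) There is a path estimator for $u$ with $|a|\le\tau^LN^{t/2-9tL/16}$.*

*(b) There is an efficiently computable function $s_\lambda$ of the seed of $u$ such that*

$$|s_\lambda|\le\tau^LN^{tL/2}\qquad\text{and}\qquad\mathbb E[s_\lambda\rho_\lambda(u)]\,v_\lambda=v_\lambda.$$

*Proof.* (a) In one round, let $\nu_0\ge\nu_1\ge\dots\ge\nu_4$ be the values of $\nu$ after $E,P_1,\dots,P_4$. The protected steps contribute the exponent

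$$\sum_{i=1}^4\Big(\frac{\nu_i}4-\frac{\nu_{i-1}}2\Big)\le-\frac{\nu_0}2-\frac{\nu_4}2.$$

For the factor $z$, draw $z$ and guess one of the at most $2^j$ nonzero entries in the relevant column of $\rho(z)$. This preserves $\nu$. So one round has a path estimator with

$$|a|\le\tau N^{-3j/4+\nu(x)/2-\nu(y)/2}.$$

Over $L$ rounds the terms involving $\nu$ telescope. Now use $3t/4<j\le t$.

(b) For one round, put

$$s=2N^{\lfloor t/2\rfloor}\,\kappa^{-j_+}\bar\kappa^{-j_-}\,\overline{\eta_\lambda(z)}\;\mathbf 1[\text{the seed of }S\text{ in }E\text{ is zero}].$$

Then $|s|\le\tau N^{t/2}$. All legs of $v_\lambda$ lie in $R$. So on the indicated event, (4) gives

$$\langle v_\lambda|\rho(P_4P_3P_2P_1E)|v_\lambda\rangle=\kappa^{j_+}\bar\kappa^{j_-}\|v_\lambda\|^2.$$

By (1), the $s$-weighted mean of the round fixes $v_\lambda$. Let $s_\lambda$ be the product of these weights over the $L$ rounds. ∎

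The product of the two bounds is $\tau^LN^{t/2-tL/16}$. We choose $c$ so small that this $\tau$ is at most $N^{t/32}$. Then always

$$|a|\,|s_\lambda|\le N^{t/2-tL/32}.\tag{6}$$

## 4. Haar integrals as derivatives at the identity

Let $\mathcal X$ be the standard basis of the Lie algebra of $G$. It consists of the matrices $|x\rangle\langle y|-|y\rangle\langle x|$ for $x<y$. For $\mathrm U(N)$ it also contains $\mathrm i(|x\rangle\langle y|+|y\rangle\langle x|)$ and $\mathrm i|x\rangle\langle x|$.

A *word* is a sequence $w=(X_1,\dots,X_m)$ in $\mathcal X$ with $1\le m\le2t$. Write $\rho(X)$ for the derived representation, and put $\rho(w)=\rho(X_1)\cdots\rho(X_m)$.

**Lemma 7.** *There are linear functionals $\Lambda_w$ on $\mathcal P_t$, whose values on monomials are tame, with the following property. If $p\in\mathcal P_t$ has mean zero on $G^0$, and $\rho$ is a tensor representation with at most $t$ legs, then*

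$$\int_{G^0}p(g)\rho(g)\,dg=\sum_w\Lambda_w(p)\,\rho(w).$$

*Proof.* Let $N'$ be the rank of $G^0$, which is $N$ or $N/2$. Write a Haar element of $G^0$ as $g=hzh^{-1}$. Here $h$ is Haar in $G$, and $z=(z_1,\dots,z_{N'})$ is an independent element of the maximal torus. We take the law of $z$ to be invariant under permutations. In the orthogonal case we also take it invariant under each inversion $z_a\mapsto z_a^{-1}$.

Let $Y_a\in\mathcal X$ generate the $a$-th circle of the torus, and let $J_a=-\mathrm i\rho(hY_ah^{-1})$. The $J_a$ commute. Their joint eigenvalues are integer vectors of $\ell_1$-norm at most $t$, and $\rho(g)=\prod_az_a^{J_a}$.

Use Newton interpolation at the nodes $m_0,m_1,m_2,\ldots=0,1,-1,2,-2,\ldots$. For every integer $m$, it gives $\zeta^m=\sum_{l\ge0}\omega_l(\zeta)q_l(m)$, where

$$q_l(m)=\prod_{i<l}(m-m_i),\qquad\omega_l(\zeta)=\sum_{i\le l}\frac{\zeta^{m_i}}{\prod_{i'\le l,\ i'\ne i}(m_i-m_{i'})}.$$

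Since $q_l(m)=0$ for $l>2|m|$, we obtain

$$\rho(g)=\sum_{l_1+\dots+l_{N'}\le2t}\ \prod_a\omega_{l_a}(z_a)\,q_{l_a}(J_a)=I+\sum_wb_w(h,z)\rho(w).$$

For the second equality, expand each $hY_ah^{-1}$ in the basis $\mathcal X$, and note that $q_l(0)=0$ for $l\ge1$. The polynomials $b_w$ in $h,\bar h,z,\bar z$ do not depend on $\rho$. They are tame, because every term of this expansion has an $O(nt)$-bit description and a coefficient bounded by $\tau$.

Define

$$\Lambda_w(p)=\mathbb E\big[p(hzh^{-1})\,b_w(h,z)\big].$$

The stated identity follows. For a monomial $p$, the integrand is a tame polynomial of degree at most $6t$ in $h,\bar h$ and at most $3t$ in $z,\bar z$. It remains to show that these moments of $h$ and of $z$ are tame.

*Moments of $h$.* Moments of odd degree vanish, as do unitary moments with unequal numbers of conjugated and unconjugated entries. Any other moment of degree $2m\le N$ is a sum over pairs of matchings of $[2m]$. Each summand is a product of Kronecker deltas times a Weingarten value [CM, §§2–3]. For $\mathrm U(N)$ and $\mathrm O(N)$ respectively, these values are

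$$\frac1{m!}\sum_{\mu\vdash m}\frac{\chi^\mu(1)\chi^\mu(\sigma)}{\prod_{(a,b)\in\mu}(N+b-a)},\qquad\frac1{(2m)!}\sum_{\mu\vdash m}\ \sum_{\sigma'\in S_2\wr S_m}\frac{\chi^{2\mu}(1)\chi^{2\mu}(\sigma\sigma')}{\prod_{(a,b)\in\mu}(N+2b-a-1)},$$

where $\sigma$ is the permutation relating the two matchings. By Frobenius's formula, a character of $S_m$ is

$$\chi^\mu(\sigma)=\sum_{\pi\in S_m}\operatorname{sgn}(\pi)\,\#\big\{\varphi:[m]\to[m]\ :\ \varphi\circ\sigma=\varphi,\ |\varphi^{-1}(a)|=\mu_a-a+\pi(a)\ \ \forall a\big\}.$$

All these sums have at most $\tau$ efficiently computable terms. So the moments of $h$ are tame.

*Moments of $z$.* By symmetry and Möbius inversion over partitions $\pi$ of $[s]$,

$$\mathbb E\prod_{a=1}^sz_a^{k_a}=\frac1{N'(N'-1)\cdots(N'-s+1)}\sum_\pi\ \int_{G^0}\prod_{b\in\pi}(-1)^{|b|-1}(|b|-1)!\,\Phi_b(g)\,dg.$$

Here $\Phi_b(g)=\operatorname{tr}g^{\sum_{a\in b}k_a}$ in the unitary case. In the orthogonal case, $\Phi_b(g)=2^{-|b|-1}\sum_\pm\operatorname{tr}g^{\sum_{a\in b}\pm k_a}$, summed over all choices of signs.

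For nonzero $k_a$ with $\sum_a|k_a|\le3t$, the integrand is a tame polynomial of degree at most $3t$. Polynomials of degree less than $N$ have the same integrals over $\mathrm{SO}(N)$ and $\mathrm O(N)$, by the first fundamental theorem of invariant theory [GW]. So the bound for the moments of $h$ applies. ∎

## 5. Cancelling the error

### Moving one angle

Call $\theta$ a *grid angle* if it is uniform on $\{2\pi a/r:0\le a<r\}$. Put

$$D(\theta)=2\sum_{m=1}^tm\sin m\theta,\qquad\text{so that }|D|\le2t^2.$$

For a grid angle, $\mathbb E[D(\theta)e^{\mathrm im\theta}]=\mathrm im$ whenever $|m|\le t$. For $X\in\mathcal X$ and $\rho$ with at most $t$ legs, $\rho(e^{\theta X})$ is a trigonometric polynomial of degree at most $t$. Hence

$$\mathbb E\big[D(\theta)\rho(e^{\theta X})\big]=\rho(X).\tag{7}$$

The next lemma trades a small change of weights for a change of nodes. It adapts Chebyshev's classical construction of equal-weight quadrature.

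**Lemma 8.** *Let $\beta\in\mathbb K$ be real, with $|\beta|\le1/(2rt)$. There are explicit angles $\vartheta_0,\dots,\vartheta_{r-1}$ such that, for every trigonometric polynomial $\varphi$ of degree at most $t$,*

$$\frac1r\sum_a\varphi(\vartheta_a)=\mathbb E\big[(1+\beta D(\theta))\varphi(\theta)\big],$$

*where $\theta$ is a grid angle. Each $e^{\mathrm i\vartheta_a}$ is algebraic, and $\vartheta_a$ is computable in time polynomial in $t$, the size of $\beta$, and the number of bits required.*

*Proof.* Let $A(\zeta)$ be the Taylor polynomial of degree $t$ of $\exp(-\mathrm ir\beta(\zeta+\dots+\zeta^t))$. Its nonconstant coefficients have absolute sum at most $e^{1/2}-1<2/3$. So on the unit circle, $\operatorname{Re}A>1/3$ and $|A'/A|<2t$.

The polynomial $Q(\zeta)=A(\zeta)-\zeta^r\,\overline{A(1/\bar\zeta)}$ has degree $r$ and coefficients in $\mathbb K$. It vanishes at $e^{\mathrm i\phi}$ exactly when

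$$r\phi-2\arg A(e^{\mathrm i\phi})\in2\pi\mathbb Z.$$

The left side has derivative at least $r-4t\ge r/2$, and it increases by $2\pi r$ over one period. Let $\phi_a$ be the unique point where it equals $2\pi a$. This point can be found by bisection. Put $\vartheta_a=-\phi_a$ for $0\le a<r$.

Then $Q(\zeta)=\prod_a(1-e^{\mathrm i\vartheta_a}\zeta)$, and $Q\equiv A\pmod{\zeta^{t+1}}$. Comparing logarithms gives $\frac1r\sum_ae^{\mathrm im\vartheta_a}=\mathrm im\beta$ for $1\le m\le t$. Negative $m$ follow by conjugation. ∎

### Gadgets

Draw a word $w=(X_1,\dots,X_m)$ so that every word has a known probability $\Pr[w]\ge N^{-O(t)}$. For example, reduce a random $O(nt)$-bit integer modulo the number of words. Then draw independent grid angles $\theta_1,\dots,\theta_m$. The resulting *gadget* and its *weight* are

$$g=e^{\theta_1X_1}\cdots e^{\theta_mX_m},\qquad D_g=\prod_{i=1}^mD(\theta_i).$$

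By (7),

$$\mathbb E[D_g\,\rho(g)\mid w]=\rho(w).\tag{8}$$

A gadget acts on at most $4t$ coordinates, so its entries are efficiently computable. In particular, the entries of $\mathbb E\rho(g)$ are tame.

### Proof of Proposition 3

Let $u$ be as in Proposition 6, and let $g,g'$ be independent gadgets with words $w,w'$. For $\mu$ in the window, we must cancel

$$A_\mu=\mathbb E\rho_\mu(gug').$$

**Step 1: express the error through the signal.** Fix $\lambda$ in the window, with tensor representation $\rho$ and $v=v_\lambda$. Put $\Gamma=\mathbb E\rho(g)$ and $T=\mathbb E\rho(u)$. For basis tuples $x$ and $y$, define

$$p_y(h)=\langle v|\rho(h)^\dagger\,\Gamma|y\rangle,\qquad p'_x(h)=\langle x|\Gamma\,\rho(h)^\dagger|v\rangle.$$

These are tame polynomials in $\mathcal P_t$ with mean zero on $G^0$. They do not depend on $L$. Since $\Gamma T\Gamma$ acts on $V_\lambda$ as $A_\lambda$,

$$\sum_{x,y}p_y(h)\,T_{yx}\,p'_x(h')=\langle v|\rho_\lambda(h)^\dagger A_\lambda\,\rho_\lambda(h')^\dagger|v\rangle.$$

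For any operator $C$ on $V_\mu$, Schur orthogonality on $G^0$ gives

$$d_\lambda^2\iint\langle v|\rho_\lambda(h)^\dagger A_\lambda\rho_\lambda(h')^\dagger|v\rangle\ \rho_\mu(h)\,C\,\rho_\mu(h')\,dh\,dh'=\begin{cases}\langle v|C|v\rangle\,A_\lambda&\text{if }\mu=\lambda,\\0&\text{otherwise.}\end{cases}$$

Take $C=\mathbb E[s_\lambda\rho_\mu(u)]$. When $\mu=\lambda$, Proposition 6(b) gives $\langle v|C|v\rangle=\|v\|^2$. Apply Lemma 7 to both integrals, divide by $\|v\|^2$, and sum over $\lambda$ in the window. The result is

$$A_\mu=\sum_{\lambda,w,w'}\psi(\lambda,w,w')\ \rho_\mu(w)\,\mathbb E[s_\lambda\rho_\mu(u)]\,\rho_\mu(w'),\tag{9}$$

where

$$\psi(\lambda,w,w')=\frac{d_\lambda^2}{\|v_\lambda\|^2}\sum_{x,y}\Lambda_w(p_y)\,T_{yx}\,\Lambda_{w'}(p'_x).$$

**Step 2: estimate the coefficients.** The linear functional $|y\rangle\mapsto\Lambda_w(p_y)$ vanishes on $W$, because $\Gamma W\subseteq W$ and $W\perp V_\lambda$. So in the formula for $\psi$ we may replace $T|x\rangle$ by the path estimator of Proposition 6(a).

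Guess $x$ and run that estimator to get $(a,y)$. Then independently estimate the tame numbers $\Lambda_w(p_y)$ and $\Lambda_{w'}(p'_x)$. This gives an efficient unbiased estimator $\hat\psi$ of $\psi(\lambda,w,w')$ with $|\hat\psi|\le N^{O(t)}|a|$. The constant in this exponent does not depend on $L$.

Now use fresh bits to guess $\lambda$, with guessing factor $q\le\tau$, and to draw $\hat\psi$. Put

$$\alpha=-\frac{q\,\hat\psi\,s_\lambda}{\Pr[w]\Pr[w']}.$$

Given $w$ and $w'$, the number $\alpha$ is independent of the gadget angles. The bits used for $\hat\psi$ are independent of the seed of $u$. So (8) and (9) give

$$\mathbb E\big[(1+\alpha D_gD_{g'})\,\rho_\mu(gug')\big]=0\qquad\text{for every }\mu\text{ in the window}.\tag{10}$$

The span of the matrix coefficients of the window is closed under complex conjugation. Hence (10) also holds with $\bar\alpha$ in place of $\alpha$, and therefore with $\operatorname{Re}\alpha$.

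**Step 3: remove the weights.** Write

$$(\operatorname{Re}\alpha)\,D_gD_{g'}=\beta\,D(\theta_1),$$

where $\theta_1$ is the first angle of $g$ and $\beta$ is the product of the remaining factors. Then $\beta$ is a real element of $\mathbb K$. It is efficiently computable and does not depend on $\theta_1$. By (6),

$$|\beta|\le N^{C_0t-tL/32},$$

where $C_0$ is an absolute constant independent of $L$. Fix a constant $L$ for which this is at most $1/(2rt)$.

The sampler first draws everything except $\theta_1$ and computes $\beta$. It then draws $\theta_1$ uniformly from the $r$ angles of Lemma 8 and outputs $U_t=gug'$.

With everything else fixed, $\rho_\mu(gug')$ is a trigonometric polynomial of degree at most $t$ in $\theta_1$. Lemma 8 and (10) therefore give $\mathbb E\rho_\mu(U_t)=0$. Since $L$ is constant, the sampler is efficient and uses $O(nt)$ bits. It remains to write $U_t$ as a circuit.

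## 6. Ancilla-free circuits

A one-qubit rotation or phase with any number of controls has an ancilla-free circuit of $O(n^2)$ gates [Bar, Corollary 7.6]. That circuit uses fixed gates and the original angle divided by powers of two.

Each $e^{\theta X}$ with $X\in\mathcal X$ is such a controlled gate, conjugated by NOT and CNOT gates. This implements the gadgets and $z$. It also lets us reset the $r$ entries of a diagonal matrix on $R$ to $1$. The matrices $B$, $\Delta$ and $H_N$ are Clifford circuits.

For the reflection $\Sigma$, it suffices to prepare the unit vector proportional to $|0\rangle-H_M|0\rangle$. All its amplitudes except the first are equal. Process the qubits in order. Rotate the current qubit by $\pi/4$ if some earlier qubit is $1$, and otherwise by the angle that gives the required conditional amplitudes. The squared cosine of that angle lies in $\mathbb Q(\sqrt2)$.

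Finally, consider the function $f$ in (2). View $x\in\mathbb F_{2^n}$ as a polynomial of degree less than $n$ over $\mathbb F_2$. Let $q$ be the least power of two with $q\ge nt$. Before reduction, each power of $x$ in (2) has degree less than $q$. It is therefore determined $\mathbb F_2$-linearly by its values on $\mathbb F_q$. By linear algebra we efficiently find tables $f_\gamma:\mathbb F_q\to\{0,1\}$ such that the integer

$$\tilde f(x)=\sum_{\gamma\in\mathbb F_q}f_\gamma(x(\gamma))$$

is congruent to $f(x)$ modulo $2$.

Each map $x\mapsto x(\gamma)$ is linear. So $\tilde f$ has an explicit Walsh expansion with at most $q^2$ terms and dyadic coefficients. Hence the diagonal matrices $(-1)^{\tilde f}$ and $\mathrm i^{\tilde f}$ are products of at most $q^2$ phases $\exp(\mathrm i\theta(-1)^{b\cdot x})$. Each such phase needs $O(n)$ CNOT gates and one rotation.

This implements $S$, $S^\circ$ and the orthogonal version of $Z$. For the unitary version use $\mathrm i^{\tilde f}(-1)^{f'}$, where $f'$ is an independent copy of $f$. These values are $t$-wise independent and uniform on the fourth roots of unity.

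This completes the proofs of Proposition 3 and Theorem 1. ∎

## 7. Proof of Theorem 2

For large $k$ we compute the correction by brute force, but only on a tiny fraction of the seeds. This device is familiar from perfect sampling [GLMP].

Let $t=2k$ and $K=(2Nt)^t$. It suffices to treat $G^0$, since for $\mathrm O(N)$ we can then multiply by an independent uniform $\mathrm{diag}(\pm1,1,\dots,1)$. All integrals below are over $G^0$, and $\mathcal P_t$ is restricted to $G^0$.

Lemma 8, equation (8) and the identity in Lemma 7 hold for every $t$. The proof of Lemma 7 also gives $|\Lambda_w(p)|\le K^{O(1)}\sup|p|$. A gadget now uses $O(\log K)$ bits.

Take the design of [OSP] for $\mathrm{SO}(N)$ or $\mathrm U(N)$ with $\varepsilon=1/K$. It uses $O(\log K)$ bits, and its matrices have entries in $\mathbb K$. Multiply it by an independent uniform scalar, which is $\pm1$ or an $r$-th root of unity respectively. The mean now has norm at most $1/K$ in every nontrivial irreducible representation occurring in $\mathcal P_t$. Indeed, each such representation either occurs in $U^{\otimes k}\otimes\bar U^{\otimes k}$ or is killed by the scalar.

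Let $u$ be a product of $L$ independent copies, and let $g$ be a gadget with word $w$. Define $p\in\mathcal P_t$ by

$$\int pf=\mathbb Ef(gu)-\int f\qquad\text{for all }f\in\mathcal P_t.$$

Then $p$ is real and has mean zero. Its Fourier expansion gives $|p|\le K^{-L}\dim\mathcal P_t\le K^{O(1)-L}$.

For each value of $u$, let $p_u(h)=p(hu)$. Then $\int pf=\int p_u(h)f(hu)\,dh$. Put $\alpha=-\operatorname{Re}\Lambda_w(p_u)/\Pr[w]$. Lemma 7 and (8) give

$$\mathbb E\big[(1+\alpha D_g)f(gu)\big]=\int f\qquad\text{for all }f\in\mathcal P_t.\tag{11}$$

The number $\alpha$ can be computed exactly in time $\mathrm{poly}(L)K^{C_1}$, where $C_1$ is an absolute constant independent of $L$. To do so, enumerate the seeds of the gadget and of one copy of the design, and raise the moment matrices of that copy to the $L$-th power. The Haar moment matrices are the projections onto the common kernels of the operators $\rho(X)$. The rest is linear algebra in dimension $K^{O(1)}$.

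Draw $m=\lceil C_1\log_2K\rceil$ further bits. If they are all zero, replace $\alpha$ by $2^m\alpha$. Otherwise replace it by $0$, without computing it. This preserves (11).

The resulting $\beta$ satisfies $|\beta|\le K^{O(1)-L}$. So for a large constant $L$ we can remove the weights as in Step 3 above. The seed length is $O(\log K)=O(k(n+\log k))$, and every circuit has $\mathrm{poly}(n,k)$ gates. The expensive computation occurs with probability at most $K^{-C_1}$, so the average running time is $\mathrm{poly}(n,k)$. ∎
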